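\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\Fa}{\mathfrak{a}}
\newcommand{\Fb}{\mathfrak{b}}
\newcommand{\Fc}{\mathfrak{c}}
\newcommand{\Fn}{\mathfrak{n}}
\newcommand{\Fo}{\mathfrak{o}}
\newcommand{\Fp}{\mathfrak{p}}
\newcommand{\Fu}{\mathfrak{u}}
\newcommand{\Fv}{\mathfrak{v}}
\newcommand{\Fx}{\mathfrak{x}}
\newcommand{\Fy}{\mathfrak{y}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\bs}{\backslash}
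\newcommand{\one}{\mathbf{1}}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{defn}[equation]{Definition}
\newtheorem*{Cconj}{Conjecture $\CC(N,m)$}

\begin{document}

\title[Central values of twists]{On the central value problem for $\GL_N\times\GL_m$ when $m\ge N/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Starting from the special pairs of Whittaker functions used in the local converse problem, we prove that the central values $L(\frac12,\pi\times\tau)$, as functions of a cuspidal representation $\tau$ of $\GL_m$, are linearly independent when $\pi$ runs over the unitary cuspidal representations of $\GL_N$ with $m<N\le 2m$. This holds over every number field, with no condition on $\pi$. As a corollary, for $N/2\le m<N$, every such $\pi$ has infinitely many twists of rank $m$ with nonzero central value, and is determined by these values.
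\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

A representation of $\GL_N$ can be probed by twisting it with representations of smaller general linear groups. Over a $p$-adic field we know how far one has to go: a generic representation is determined by the gamma factors of its twists of rank at most $[\frac N2]$. This is Jacquet's conjecture, proved for $N$ prime by Adrian, Liu, Stevens and Xu~\cite{ALSX16}, following Jiang, Nien and Stevens~\cite{JNS15}, and in general by Chai~\cite{Ch19} and by Jacquet and Liu~\cite{JL18}. Over a number field one expects a single number for each twist to be enough, namely the central value of its $L$-function.

Let $F$ be a number field, with ring of ad\`eles $\BA$, and embed $\BR_+$ in $\BA^\times$ diagonally at the archimedean places. We write $\CT_m$ for the set of cuspidal automorphic representations of $\GL_m(\BA)$ whose central character is trivial on $\BR_+$. For $F=\BQ$, this says that the central character has finite order. Some such normalization is needed, since otherwise the twists $\tau|\det|^{iy}$ would give access to the whole critical line. For $\pi$ a unitary cuspidal representation of $\GL_N(\BA)$, with $N>m$, we write $L(s,\pi\times\tau)$ for the product over the finite places of the local factors of~\cite{JPSS83}. It is an entire function~\cite{CPS04}. The expectation can now be put as follows.

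\begin{Cconj}
Let $\pi,\pi'$ be unitary cuspidal automorphic representations of $\GL_N(\BA)$.
\begin{enumerate}
\item[(i)] There are infinitely many $\tau\in\CT_m$ with $L(\frac12,\pi\times\tau)\ne0$.
\item[(ii)] If there is a constant $c$ such that $L(\frac12,\pi\times\tau)=c\,L(\frac12,\pi'\times\tau)$ for all but finitely many $\tau\in\CT_m$, then $\pi\simeq\pi'$.
\end{enumerate}
\end{Cconj}

For $m=1$, part (i) is due to Rohrlich~\cite{Ro89} when $N=2$ and, over $\BQ$, to Luo~\cite{Lu05} when $N=3$ and to Radziwi\l\l{} and Yang~\cite{RY23} when $N=4$. For $m=2$ and forms of level one over $\BQ$, see Li~\cite{Li09} when $N=3$, and Blomer, Li and Miller~\cite{BLM19} when $N=4$ and $\pi$ is self-dual. The case $m=N-1$ is accessible through the integral representation, and Jana and Nunes~\cite{JN21} even obtain simultaneous nonvanishing there, under hypotheses on $F$ and $\pi$. Part (ii) goes back to Luo and Ramakrishnan~\cite{LR97} for $N=2$; see~\cite{CD05,Liu10} for results when $N=3$. We know of no earlier proof of either part for any pair with $N\ge5$ and $m\le N-2$.

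Here we prove Conjecture $\CC(N,m)$ whenever $N/2\le m<N$ (see Corollary~\ref{cor:main}). It follows from a stronger statement.

\begin{thm}\label{thm:main}
Let $m\ge1$. For $1\le i\le r$, let $\pi_i$ be a unitary cuspidal automorphic representation of $\GL_{N_i}(\BA)$, with $m<N_i\le 2m$. Suppose that the $\pi_i$ are pairwise non-isomorphic, and let $c_1,\dots,c_r\in\BC$ be not all zero. Then there is a nonzero ideal $\Fn$ with the following property. For all but $O(P^{3/4})$ of the prime ideals $\Fp$ of norm at most $P$, there is $\tau\in\CT_m$, of conductor $\Fp^2$ times a divisor of $\Fn$, such that
\[
\sum_{i=1}^r c_i\,L(\tfrac12,\pi_i\times\tau)\ne0.
\]
\end{thm}

No hypothesis is made on the local components of the $\pi_i$; in particular, they need not be tempered. For even $N$ we reach the rank in Jacquet's conjecture, while for odd $N$ we need one more. We do not expect the bound to be optimal, but our argument says nothing about $m<N/2$.

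We now outline the proof. The idea we take from~\cite{JNS15,ALSX16} is to compare different representations through Whittaker functions which agree on the mirabolic subgroup. In Section~\ref{S:matched} we use such functions to reduce Theorem~\ref{thm:main} to the nonvanishing of one period. The local data are constructed in Sections~\ref{S:companion} and~\ref{S:unram}. As in~\cite{BH98,ALSX16}, the character attached to a companion matrix restricts to the standard character of the unipotent subgroup, whatever the characteristic polynomial; this lets us force $\tau$ to be cuspidal.

The main new point is in Section~\ref{S:unip}. When $m\ge N-m$, the period can be rewritten in terms of bounded automorphic functions on a copy of $\GL_2$ embedded diagonally in $\GL_N$. We get there by the exchange of roots of Ginzburg, Rallis and Soudry~\cite{GRS11}; a local argument of a similar kind accounts for the bound $[\frac N2]$ in~\cite{JL18}. The period itself is used for $(N,m)=(3,2)$ by Kwan~\cite{Kw24}. What remains is the classical problem for $\GL_2\times\GL_1$, but for functions which are not Hecke eigenforms. We treat it in Section~\ref{S:GL2}, in the spirit of~\cite{Ro89,BR94}, avoiding the difficulty caused by units by allowing characters of infinite order, as in~\cite{BB11}. The pieces are assembled in Section~\ref{S:central}.

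\subsection{Notation}

Put $d=[F:\BQ]$, so that the id\`elic norm of $t\in\BR_+$ is $|t|=t^d$. For a finite place $v$, the symbols $\Fo_v,\Fp_v,\varpi_v,q_v$ have their usual meaning, and we drop $v$ when no confusion can arise. We fix a nontrivial character $\psi$ of $\BA/F$ and use self-dual additive measures. We say that $\psi_v$ has \emph{level} $j$ if it is trivial on $\Fp_v^j$ but not on $\Fp_v^{j-1}$. For an algebraic group $H$ over $F$ we put $[H]=H(F)\bs H(\BA)$; this has volume $1$ when $H$ is unipotent.

We write $G_n=\GL_n$ and $U_n$ for its upper triangular unipotent subgroup, with character $\psi(u)=\psi(\sum u_{j,j+1})$. The integer $m\ge1$ is fixed, and we abbreviate $G=G_m$ and $U=U_m$. We embed $G$ in $G_N$ by $h\mapsto\diag(h,1_{N-m})$, and identify a scalar with the corresponding central element of $G$. We put $K_v=G(\Fo_v)$ and $K_v(j)=1+\Fp_v^jM_m(\Fo_v)$. Right translation is denoted by $R$. Automorphic representations are realized on their smooth vectors.

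For a row vector $x$ of length $m-1$, we put
\[
w(x)=\begin{pmatrix}0&1_{m-1}\\1&x\end{pmatrix},\qquad w=w(0),
\]
and, for a function $f$ on $G(F_v)$,
\[
\CO_v(f)=\int_{F_v^{m-1}}f(w(x))\,\psi_v^{-1}(x_1)\,dx .
\]
When $m=1$, this means $\CO_v(f)=f(1)$.

\section{Matched Whittaker functions}\label{S:matched}

In this section we reduce Theorem~\ref{thm:main} to a statement about periods. For background on Rankin--Selberg integrals we refer to~\cite{Co07}.

Let $\pi$ be a unitary cuspidal representation of $G_N(\BA)$, with $N>m$. To a function $W$ in the $\psi_v$-Whittaker model of $\pi_v$ we attach the function
\[
h\longmapsto|\det h|^{-(N-m-1)/2}\,W(h),\qquad h\in G(F_v),
\]
and we write $\CK(\pi_v)$ for the space of functions so obtained. It is stable under $R(G(F_v))$. Let $\CS_v$ be the space of smooth functions $f$ on $G(F_v)$ which satisfy $f(uh)=\psi_v(u)f(h)$ for $u\in U(F_v)$ and have compact support modulo $U(F_v)$.

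\begin{lem}\label{lem:kirillov}
For every place $v$, we have $\CS_v\subset\CK(\pi_v)$.
\end{lem}

\begin{proof}
Since $U\bs G$ is closed in $U_{N-1}\bs G_{N-1}$, an element of $\CS_v$, multiplied by $|\det|^{(N-m-1)/2}$, extends to a smooth $\psi_v$-equivariant function on $G_{N-1}(F_v)$ with compact support modulo $U_{N-1}(F_v)$. Every such function is the restriction of a Whittaker function of $\pi_v$, by~\cite{GK75} for finite $v$ and~\cite[Proposition~5]{J10} for infinite $v$.
\end{proof}

Suppose that $v$ is finite, that $\psi_v$ has level $0$, and that $\pi_v$ is unramified with Satake parameter $A$. By Shintani's formula~\cite{Sh76}, the normalized spherical Whittaker function gives the right $K_v$-invariant function $f_A\in\CK(\pi_v)$ with
\begin{equation}\label{eqn:shintani}
f_A(\varpi^\lambda)=\delta^{1/2}(\varpi^\lambda)\,q^{-|\lambda|/2}s_\lambda(A)
\quad\text{for }\lambda_1\ge\dots\ge\lambda_m\ge0,
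\end{equation}
and $f_A(\varpi^\lambda)=0$ for other $\lambda$. Here $\delta$ is the modulus character of the Borel subgroup of $G$ and $s_\lambda$ is the Schur polynomial.

For $f\in\CK(\pi_v)$, and $W'$ in the $\psi_v^{-1}$-Whittaker model of an irreducible generic representation $\tau_v$ of $G(F_v)$, the local Rankin--Selberg integral is
\[
\Psi(s,f,W')=\int_{U(F_v)\bs G(F_v)}f(h)W'(h)|\det h|^{s-1/2}\,dh .
\]
The following plays the role of the special pairs of~\cite{JNS15,ALSX16}. Let $\pi_1,\dots,\pi_r$ be as in Theorem~\ref{thm:main}.

\begin{defn}
A family $(f_{i,v})_{i}$, with $f_{i,v}\in\CK(\pi_{i,v})$, is \emph{matched} if for all $\tau_v$ and $W'$ there is an entire function $e_v(s)$, independent of $i$, such that
\[
\Psi(s,f_{i,v},W')=e_v(s)\,L(s,\pi_{i,v}\times\tau_v)\qquad(\operatorname{Re}s\gg0),
\]
where the $L$-factor is omitted if $v$ is infinite. We say that $\tau_v$ \emph{occurs} in the family if $e_v\ne0$ for some $W'$.
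\end{defn}

There are two immediate examples. If $v$ is infinite and $f\in\CS_v$, then the constant family $f_{i,v}=f$ is matched. If $\psi_v$ has level $0$, the $\pi_{i,v}$ are unramified with parameters $A_i$, and $T$ is in the spherical Hecke algebra of $G(F_v)$, then the family $(R(T)f_{A_i})_i$ is matched, and only unramified representations occur in it. Indeed, we may average $W'$ over $K_v$ and move $T$ onto it; then Shintani's formula and the Cauchy identity give the claim. For $T$ the identity and $W'$ the normalized spherical function, we have $e_v=1$.

Now let $f=\prod_vf_v$, where $f_v\in\CK(\pi_v)$ is the function~\eqref{eqn:shintani} for almost all $v$, and let $\varphi\in\pi$ be a cusp form whose Whittaker function gives $f$. We put
\[
\CP_f(h)=\sum_{\gamma\in U(F)\bs G(F)}f(\gamma h),\qquad h\in G(\BA).
\]
Let $Y$ be the unipotent radical of the standard parabolic subgroup of $G_N$ of type $(m+1,1,\dots,1)$. The Fourier expansion of $\varphi$ shows that the sum converges absolutely and locally uniformly, and that
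\begin{equation}\label{eqn:proj}
\CP_f(h)=|\det h|^{-(N-m-1)/2}\int_{[Y]}\varphi(yh)\psi^{-1}(y)\,dy .
\end{equation}
Moreover, for every $\ell\ge0$ we have the standard bound
\begin{equation}\label{eqn:decay}
\CP_f(h)\ll_\ell\min\left(|\det h|,|\det h|^{-1}\right)^\ell,
\end{equation}
whose proof is recalled after Lemma~\ref{lem:exchange}. We say that $\CP_f$ is \emph{cuspidal} if its constant terms along the proper parabolic subgroups of $G$ vanish. The period we shall study is
\[
J(f)=\int_{\BR_+}\int_{[U]}\CP_f(ut)\,\psi^{-1}(u)\,du\,\frac{dt}t .
\]

\begin{prop}\label{prop:reduction}
For $1\le i\le r$, let $f_i=\prod_vf_{i,v}$ be such a function for $\pi_i$. Suppose that $(f_{i,v})_i$ is matched for every $v$, that each $\CP_{f_i}$ is cuspidal, and that $\sum_ic_iJ(f_i)\ne0$. Then there is $\tau\in\CT_m$ such that every $\tau_v$ occurs in $(f_{i,v})_i$ and $\sum_ic_iL(\frac12,\pi_i\times\tau)\ne0$.
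\end{prop}

\begin{proof}
Put $\CP=\sum_ic_i\CP_{f_i}$. By~\eqref{eqn:decay}, the function $h\mapsto\int_{\BR_+}\CP(th)\,dt/t$ is continuous and bounded on the space $\BR_+G(F)\bs G(\BA)$, which has finite volume. It is cuspidal, and it is nonzero since its Whittaker coefficient at $1$ is $\sum_ic_iJ(f_i)$. Hence there are $\tau\in\CT_m$ and a factorizable $\varphi'\in\tau$ such that
\[
Z(s)=\int_{[G]}\CP(h)\varphi'(h)|\det h|^{s-1/2}\,dh
\]
is nonzero at $s=\frac12$. The function $Z$ is entire, by~\eqref{eqn:decay}. For $\operatorname{Re}s$ large it unfolds to
\[
Z(s)=\prod_ve_v(s)\cdot\sum_ic_iL(s,\pi_i\times\tau),
\]
where almost all the $e_v$ are $1$. This identity persists for all $s$, and we evaluate it at $s=\frac12$.
\end{proof}

\section{Companion matrices}\label{S:companion}

In this section $v$ is a finite place, at which the $\pi_i$ may be ramified. We say that $f\in\CS_v$ is \emph{elliptic} if it transforms on the right by a character $\theta$ of $K_v(1)$ with the following property: $\theta$ is nontrivial on $K_v(1)\cap k^{-1}U'(F_v)k$, for every $k\in K_v$ and the unipotent radical $U'$ of every proper standard parabolic subgroup of $G$.

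\begin{lem}\label{lem:cusp}
If some component $f_v$ of $f$ is elliptic, then $\CP_f$ is cuspidal.
\end{lem}

\begin{proof}
Let $\CP'$ be the constant term of $\CP_f$ along $U'$. Given $h\in G(\BA)$, write $h_v=pk$, with $p$ upper triangular and $k\in K_v$. For $u\in K_v(1)\cap U'(F_v)$ we have $h\cdot k^{-1}uk=pup^{-1}\cdot h$, so $\theta(k^{-1}uk)\CP'(h)=\CP'(h)$. Thus $\CP'(h)=0$.
\end{proof}

\begin{lem}\label{lem:companion}
There is $f\in\CS_v$ with $\CO_v(f)\ne0$. If $\psi_v$ has level $2$, then $f$ can be chosen elliptic.
\end{lem}

\begin{proof}
For the first statement, take $j$ large, put $f(ukw)=\psi_v(u)$ for $u\in U(F_v)$ and $k\in K_v(j)$, and extend by zero. Then $\CO_v(f)=\vol(\Fp^j)^{m-1}$.

Suppose now that $\psi_v$ has level $2$. The fibres of the norm map $\mathbb F_{q^m}^\times\to\mathbb F_q^\times$ have $1+q+\dots+q^{m-1}$ elements, which is more than the number of elements lying in proper intermediate fields. So there is a polynomial $X^m-\beta_1X^{m-1}-\dots-\beta_m$ over $\Fo$, with $\beta_m=1$, which is irreducible modulo $\Fp$. Let $\beta$ be its companion matrix, with first row $(\beta_1,\dots,\beta_m)$, ones on the subdiagonal, and zeros elsewhere. Then
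\[
\psi_\beta(k)=\psi_v(\tr\beta(k-1))
\]
is a character of $K_v(1)$, and it agrees with $\psi_v$ on $K_v(1)\cap U(F_v)$. We can therefore define $f\in\CS_v$, supported on $U(F_v)K_v(1)w$, by $f(ukw)=\psi_v(u)\psi_\beta(k)$.

This function transforms on the right by $\theta(k)=\psi_\beta(wkw^{-1})$. If $\theta$ were trivial on some $K_v(1)\cap k^{-1}U'(F_v)k$, then a conjugate of $\beta$ would be block triangular modulo $\Fp$, which is impossible. So $f$ is elliptic. Finally,
\[
w(x)w^{-1}=\begin{pmatrix}1_{m-1}&0\\x&1\end{pmatrix}
\]
lies in $U(F_v)K_v(1)$ only when $x\equiv0\pmod\Fp$, and then $\psi_\beta$ takes the value $\psi_v(x_1)$ on it. Hence $\CO_v(f)=\vol(\Fp)^{m-1}$.
\end{proof}

\begin{lem}\label{lem:twist}
Let $f\in\CS_v$. There is a character $\eta$ of $F_v^\times$ such that the constant family $f_{i,v}=(\eta\circ\det)f$ is matched. The representations occurring in it have bounded conductor.
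\end{lem}

\begin{proof}
Choose $j\ge1$ such that $f$ is right $K_v(j)$-invariant, and such that all members of the supercuspidal supports of the $\pi_{i,v}$ have central character trivial on $1+\Fp^j$. Choose $\eta$ with $\eta^{m!}$ nontrivial on $1+\Fp^j$.

The integral $\Psi(s,(\eta\circ\det)f,W')$ is entire. Suppose that it is nonzero. Then $\tau_v\otimes\eta$ has a nonzero $K_v(j)$-fixed vector. This leaves finitely many inertial classes for the supercuspidal support of $\tau_v$, so its conductor is bounded. It also shows that a member of this support, on $G_n(F_v)$ say, has central character $\eta^{-n}$ on $1+\Fp^j$, and this is nontrivial. So no member is an unramified twist of the contragredient of a member of the support of $\pi_{i,v}$. By~\cite[Sections~8 and~9]{JPSS83}, it follows that $L(s,\pi_{i,v}\times\tau_v)=1$ for all $i$.
\end{proof}

Multiplication by $\eta\circ\det$ preserves ellipticity, and multiplies $\CO_v(f)$ by $\eta(\det w)$.

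\section{Unramified places}\label{S:unram}

Throughout this section, $v$ is a finite place at which $\psi_v$ has level $0$ and all the $\pi_i$ are unramified. We need two constructions. The first will separate the $\pi_i$ from one another.

\begin{lem}\label{lem:separate}
Let $A\ne A'$ be Satake parameters of representations of $G_N(F_v)$ and $G_{N'}(F_v)$, with $N,N'>m$. Then $\CO_v(f_A)=1$, and there is a spherical Hecke operator $T$ of $G(F_v)$ such that
\[
\CO_v(R(T)f_A)\ne0,\qquad \CO_v(R(T)f_{A'})=0.
\]
\end{lem}

\begin{proof}
We first show that there are constants $o_\lambda$, almost all zero and with $o_0=1$, such that
\begin{equation}\label{eqn:Ofinite}
\CO_v(f)=\sum_{\lambda\text{ dominant}}o_\lambda f(\varpi^\lambda)\qquad\text{for right $K_v$-invariant }f\in\CS_v .
\end{equation}
We may assume $m\ge2$. Write $w(x)=u\varpi^\lambda k$, with $u\in U(F_v)$ and $k\in K_v$. From the determinant, the last row, and the first column of the inverse, we get
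\[
|\lambda|=0,\qquad q^{-\lambda_m}=\max(1,|x_1|,\dots,|x_{m-1}|),\qquad q^{\lambda_1}=\max(1,|x_1|).
\]
Row $m-1$ of $w(x)$ has norm $1$, so $|u_{m-1,m}\varpi^{\lambda_m}|\le1$, and hence $u_{m-1,m}\in\Fo$. For $\epsilon\in\Fo^\times$ we have
\[
w(\epsilon x)=\diag(1_{m-1},\epsilon)\,w(x)\,\diag(\epsilon^{-1},1_{m-1}),
\]
and it follows that $f(w(\epsilon x))=f(w(x))$. Averaging over $\epsilon$, we see that the region $|x_1|>q$ does not contribute to $\CO_v(f)$. There are only finitely many dominant $\lambda$ with $|\lambda|=0$ and $\lambda_1\le1$, and $\lambda=0$ exactly when $x\in\Fo^{m-1}$. This proves~\eqref{eqn:Ofinite}. As $\CO_v$ only sees matrices with unit determinant, and $\lambda_m\ge0$ on the support of $f_A$, we also get $\CO_v(f_A)=1$.

For a right $K_v$-invariant $f\in\CS_v$, put
\[
\hat f(z)=\sum_\lambda f(\varpi^\lambda)\delta^{-1/2}(\varpi^\lambda)s_\lambda(z),\qquad z\in(\BC^\times)^m .
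\]
By Shintani's formula, this is the integral of $f$ against the spherical $\psi_v^{-1}$-Whittaker function with parameter $z$. So a Hecke operator multiplies $\hat f$ by a symmetric Laurent polynomial, and by the Satake isomorphism every such polynomial arises. By~\eqref{eqn:Ofinite} and the orthogonality of characters, there is a nonzero symmetric Laurent polynomial $j$ such that $\CO_v(f)$ is the integral of $\hat fj$ over the compact unitary group. If $f\ne0$, we can choose $T$ to multiply by the complex conjugate of $\hat fj$ on that group, and then $\CO_v(R(T)f)>0$.

Since $A\ne A'$, there is $n$ with $s_{(n)}(A)\ne s_{(n)}(A')$. Apply the above to the restriction $f$ of $f_A-f_{A'}$ to the matrices whose determinant has valuation $n$. We get $T_1$ with $\CO_v(R(T_1)f)\ne0$, and we may suppose that $T_1$ is supported on the same set of matrices. Then $\CO_v(R(T_1)f_A)\ne\CO_v(R(T_1)f_{A'})$, and $T=T_1-\CO_v(R(T_1)f_{A'})\one_{K_v}$ is as required.
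\end{proof}

The second construction will be used at the varying prime. Put
\[
\Phi_v=\one_{1+\Fp^2}-q^{-1}\one_{1+\Fp},
\]
and let $X_v$ be a set of representatives modulo $\Fo$ for the elements of $F_v$ of valuation $-2$. Then
\begin{equation}\label{eqn:Phi}
\Phi_v(y)=q^{-2}\sum_{x\in X_v}\psi_v(x(y-1))\qquad\text{for }y\in\Fo .
\end{equation}
Test vectors of the following kind appear in~\cite{BKL20}.

\begin{lem}\label{lem:multiplier}
Let $A_i$ be the Satake parameter of $\pi_{i,v}$. The functions $h\mapsto\Phi_v(h_{m,1})f_{A_i}(h)$ form a matched family, and every representation occurring in it has conductor $\Fp^2$.
\end{lem}

\begin{proof}
Translating a Whittaker function on the right by the elementary matrix with entry $x$ in position $(1,m+1)$ multiplies its value at $h\in G(F_v)$ by $\psi_v(xh_{m,1})$. So, by~\eqref{eqn:Phi}, our functions lie in $\CK(\pi_{i,v})$.

Given $W'$, put $W''(h)=\int_{K_v}\Phi_v(k_{m,1})W'(hk)\,dk$. Since $\Phi_v$ is supported on units and $\lambda_m\ge0$ on the support of $f_{A_i}$, the Iwasawa decomposition shows that the local integral is
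\begin{equation}\label{eqn:localint}
\sum_{\lambda_1\ge\dots\ge\lambda_m=0}\delta^{-1/2}(\varpi^\lambda)\,s_\lambda(A_i)\,q^{-s|\lambda|}\,W''(\varpi^\lambda).
\end{equation}
Suppose that $W''\ne0$. This function is fixed by the matrices in $K_v$ with last row congruent to $(0,\dots,0,1)$ modulo $\Fp^2$. On the other hand, its average over the scalars in $1+\Fp$ is zero, since the same is true of $\Phi_v$. So the central character of $\tau_v$ is nontrivial on $1+\Fp$. By~\cite{JPSS81}, the conductor of $\tau_v$ is exactly $\Fp^2$ and $W''$ is a newvector.

Write $L(s,\tau_v)=\prod_{j=1}^m(1-z_jq^{-s})^{-1}$, with $z_m=0$. By~\cite{Ma13,Mi14}, we have $W''(\varpi^\lambda)=W''(1)\delta^{1/2}(\varpi^\lambda)s_\lambda(z)$ for the $\lambda$ in~\eqref{eqn:localint}. By the Cauchy identity, that sum is
\[
W''(1)\prod_{a\in A_i}\prod_j(1-az_jq^{-s})^{-1}=W''(1)\,L(s,\pi_{i,v}\times\tau_v).\qedhere
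\]
\end{proof}

\section{Unipotent subgroups}\label{S:unip}

We return to a single unitary cuspidal representation $\pi$ of $G_N(\BA)$, and put $k=N-m$. We name the standard basis of $F^N$ as $b_1,\dots,b_m,a_1,\dots,a_k$, and write $V_b,V_a$ for the spans of the two parts. For basis vectors $u,u'$, let $E(u,u')$ be the elementary matrix taking $u'$ to $u$. We put
\[
\beta_0=\sum_{j<m}E(b_{j+1},b_j)+\sum_{i<k}E(a_{i+1},a_i),\qquad \chi(g)=\psi(\tr\beta_0(g-1)).
\]
Thus $\beta_0$ is the direct sum of the companion matrices of $X^m$ and $X^k$. We call a nilpotent associative subalgebra $\Fu$ of $M_N(F)$ \emph{admissible} if $\tr(\beta_0\Fu^2)=0$. In that case $\chi$ is a character of $[1+\Fu]$, and for $\varphi\in\pi$ we put
\[
\varphi^\Fu(g)=\int_{[1+\Fu]}\varphi(ug)\chi^{-1}(u)\,du .
\]
The following is a form of~\cite[Lemma~7.1]{GRS11}.

\begin{lem}\label{lem:exchange}
Let $V'$ be spanned by some of the $b_j$, let $1\le i<k$, and put $\Fx=\Hom(Fa_{i+1},V')$ and $\Fy=\Hom(V',Fa_i)$. Suppose that $\Fu=\Fc\oplus\Fx$ and $\Fu'=\Fc\oplus\Fy$ are admissible, where $\Fc$ is an ideal in both and contains $E(a_i,a_{i+1})$. Let $H$ be a subgroup of $G_N(\BA)$ which normalizes $1+\Fu_\BA$ and $1+\Fu'_\BA$ and fixes $\chi$ on each, and let $\Delta$ be the modulus of its action on $(\Fu/\Fc)_\BA$. Then for every $\varphi\in\pi$ there is $\varphi'\in\pi$ such that
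\[
\varphi^\Fu(h)=\Delta(h)\,\varphi'^{\,\Fu'}(h)\qquad\text{for all }h\in H .
\]
\end{lem}

\begin{proof}
For $x\in\Fx_\BA$ and $y\in\Fy_\BA$, the commutator of $1+x$ and $1+y$ is $1-yx\in1+\Fc_\BA$, and $\chi(1-yx)$ puts $\Fx_\BA$ and $\Fy_\BA$ in duality. Fourier expansion along $[1+\Fy]$ gives $\varphi^\Fc(g)=\sum_{\xi\in\Fx}\varphi^{\Fu'}((1+\xi)g)$, and integration over $[1+\Fx]$ then gives
\[
\varphi^\Fu(g)=\int_{\Fx_\BA}\varphi^{\Fu'}((1+x)g)\,dx .
\]
For $h\in H$, we have $h^{-1}(1+x)h=c(1+x')$, with $x'\in\Fx_\BA$, $c\in1+\Fc_\BA$ and $\chi(c)=1$. Hence
\[
\varphi^\Fu(h)=\Delta(h)\int_{\Fx_\BA}\varphi^{\Fu'}(h(1+x))\,dx .
\]
By the theorem of Dixmier and Malliavin~\cite{DM78}, we may assume that $\varphi=\int_{\Fy_\BA}\phi(y)R(1+y)\varphi_1\,dy$, with $\varphi_1\in\pi$ and $\phi\in C_c^\infty(\Fy_\BA)$. Then
\[
\varphi^{\Fu'}(h(1+x))=\hat\phi(x)\,\varphi_1^{\Fu'}(h(1+x)),\qquad \hat\phi(x)=\int_{\Fy_\BA}\phi(y)\chi(1-yx)\,dy .
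\]
As $\hat\phi$ is a Schwartz function, $\varphi'=\int_{\Fx_\BA}\hat\phi(x)R(1+x)\varphi_1\,dx$ is a smooth vector of $\pi$, and it is as required.
\end{proof}

We can now recall the proof of~\eqref{eqn:decay}. For $1\le i\le k$, let $\Fv_i$ be spanned by the $E(a_j,a_{j'})$ with $j<j'$, by $\Hom(Fa_j,V_b)$ for $j>i$, and by $\Hom(V_b,Fa_j)$ for $j<i$. Then $1+\Fv_1=Y$. Lemma~\ref{lem:exchange} applies to $\Fv_i,\Fv_{i+1}$, with $H=G(\BA)$ and $\Delta=|\det|$, so there is $\varphi'\in\pi$ with
\[
\CP_f(h)=|\det h|^{-(k-1)/2}\varphi^{\Fv_1}(h)=|\det h|^{(k-1)/2}\varphi'^{\,\Fv_k}(h).
\]
By rapid decay and reduction theory, a cusp form in $\pi$ is $O(\delta_Q^{-\ell})$ on $Q(\BA)$, for each maximal parabolic subgroup $Q$ and each $\ell\ge0$. We apply this to the stabilizer of $V_b$, which contains $1+\Fv_1$ and has modulus $|\det h|^k$ at $h$, and to the stabilizer of $V_a$, which contains $1+\Fv_k$ and has modulus $|\det h|^{-k}$. This gives~\eqref{eqn:decay}.

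\medskip

The entry $\gamma_{m,1}$ of $\gamma\in G(F)$ depends only on the double coset $U(F)\gamma U(F)$. So, for $\alpha\in F$ and $t\in\BR_+$, we can define
\[
I_\alpha(f,t)=\int_{[U]}\ \sum_{\substack{\gamma\in U(F)\bs G(F)\\ \gamma_{m,1}=\alpha}}f(\gamma ut)\,\psi^{-1}(u)\,du .
\]
The next result says that these are Fourier coefficients on $\GL_2$. It is the only place where we use the inequality $N\le 2m$. We write
\[
n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad a(t)=\begin{pmatrix}t&0\\0&1\end{pmatrix}.
\]

\begin{prop}\label{prop:GL2}
Suppose that $k\le m$, and put $\kappa=\frac12(k-1)(m-k)\ge0$. Given $f$, there are a compact open subgroup $K'$ of $\GL_2(\BA_{\rm fin})$ and smooth functions $\Theta_t$ on $[\GL_2]/K'$, for $t\in\BR_+$, such that
\[
\sum_{\alpha\in F}I_\alpha(f,t)\,\psi(\alpha x)=|t|^\kappa\,\Theta_t(n(x)a(t))\qquad\text{for }x\in\BA .
\]
The functions $\Theta_t$, and each of their archimedean right derivatives, are bounded uniformly in $t$.
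\end{prop}

\begin{proof}
For $1\le i\le k$, let $L_i$ be the plane with basis $b_i,a_i$, and let $L$ be the span of $b_{k+1},\dots,b_m$. Embed $\GL_2$ in $G_N$ by letting it act in the standard way on each $L_i$ and trivially on $L$; call this embedding $\iota$. Then $\iota(n(x))=1+xD$, where $D=\sum_{i\le k}E(b_i,a_i)$. Let $H$ be the group generated by the $\iota(n(x))$ and by $\BR_+\subset G(\BA)$.

Consider sequences $\nu$ with $1=\nu_1\le\dots\le\nu_m\le k$ and $\nu_{j+1}\le\nu_j+1$; note that $\nu_j\le j$. Let $\Fu_\nu$ be spanned by
\begin{gather*}
E(b_j,b_{j'})\quad(j<j'),\qquad E(a_i,a_{i'})\quad(i<i'),\\
E(b_j,a_i)\quad(i>\nu_j),\qquad E(a_i,b_j)\quad(i<\nu_j).
\end{gather*}
This is a nilpotent algebra, because $\nu$ is nondecreasing. It is admissible, because $\nu_j<i<\nu_{j'}$ forces $j'\ge j+2$, and $i<\nu_j<i'$ forces $i'\ge i+2$.

We claim that $H$ normalizes $\Fu_{\nu,\BA}$ and fixes $\chi$ on it. This is clear for $\BR_+$. Conjugation by $1+xD$ takes $y$ to $y+x[D,y]-x^2DyD$. With the convention that terms containing a nonexistent basis vector are zero, we have
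\begin{align*}
[D,E(b_j,b_{j'})]&=-E(b_j,a_{j'}),& [D,E(a_i,a_{i'})]&=E(b_i,a_{i'}),\\
[D,E(a_i,b_j)]&=E(b_i,b_j)-E(a_i,a_j),& [D,E(b_j,a_i)]&=0,
\end{align*}
and the only nonzero products $DyD$ are $DE(a_i,b_j)D=E(b_i,a_j)$. All these lie in $\Fu_\nu$, since $\nu_j\le j$. They are also killed by $\tr(\beta_0\,\cdot)$. The one case to check is $E(a_i,b_{i+1})\in\Fu_\nu$; then $i<\nu_{i+1}\le k$, so both terms of the bracket are present, and they cancel. This proves the claim.

We start from $\nu=(1,\dots,1)$, for which $1+\Fu_\nu=UY$. The matrix $1+xD$ is the product of $1+xE(b_1,a_1)$ and an element of $Y(\BA)$ on which $\chi$ is trivial. Moving $1+xE(b_1,a_1)$ to the left of $\gamma u$, in the expansion~\eqref{eqn:proj}, produces the factor $\psi(x\gamma_{m,1})$. Therefore
\begin{equation}\label{eqn:start}
\sum_\alpha I_\alpha(f,t)\psi(\alpha x)=|t|^{-m(k-1)/2}\,\varphi^{\Fu_{(1,\dots,1)}}(\iota(n(x))\,t).
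\end{equation}

Now, for $i=1,\dots,k-1$ in turn, we raise $\nu_m,\nu_{m-1},\dots,\nu_{i+1}$ from $i$ to $i+1$, one at a time and in this order. All the sequences met are of the kind considered, and the last is $\nu^*_j=\min(j,k)$. Each step replaces $E(b_j,a_{i+1})$ by $E(a_i,b_j)$. The intersection of two consecutive algebras has codimension one in each, so is an ideal in each. Thus Lemma~\ref{lem:exchange} applies, with $\Delta(\iota(n(x))t)=|t|$. There are $m(k-1)-\frac12k(k-1)$ steps, so there is $\varphi'\in\pi$ for which~\eqref{eqn:start} equals
\[
|t|^\kappa\,\varphi'^{\,\Fu_{\nu^*}}(\iota(n(x))\,t).
\]

We have $\Fu_{\nu^*}=\Fu'\oplus\Fu''$. Here $1+\Fu'$ is the unipotent radical of the parabolic subgroup with successive blocks $L_1,\dots,L_{k-1},L_k\oplus L$, and $\Fu''$ is spanned by the $E(b_j,b_{j'})$ with $k\le j<j'$. On $1+\Fu'$, the character $\chi$ is $\psi$ of the sum of the traces of the blocks in $\Hom(L_{i+1},L_i)$. So $\iota(\GL_2)$ normalizes $1+\Fu'$ and fixes $\chi$ on it. Also, $\Fu''$ commutes with $H$, and $t=\iota(a(t))t'$, where $t'$ acts by the scalar $t$ on $L$ and trivially on the $L_i$. Let $\Omega$ be a relatively compact fundamental domain for $[1+\Fu'']$, and put
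\[
\Theta_t(g)=\int_\Omega\varphi'^{\,\Fu'}(\iota(g)\,t'u)\,\chi^{-1}(u)\,du .
\]
This is left invariant under $\GL_2(F)$ and satisfies the required identity. Since $t'$ commutes with $\iota(\GL_2)$ and $\Omega$ is bounded, the remaining assertions hold because $\varphi'$ is fixed by an open subgroup of $G_N(\BA_{\rm fin})$ and is bounded, together with each of its derivatives.
\end{proof}

\section{Fourier coefficients on $\GL_2$}\label{S:GL2}

Let $K'$ be a compact open subgroup of $\GL_2(\BA_{\rm fin})$, and let $\Theta$ be a smooth function on $[\GL_2]/K'$ which is bounded, together with each of its archimedean right derivatives. We fix $t\in\BR_+$ with $t\le1$, and write
\[
\Theta(n(x)a(t))=\sum_{\alpha\in F}\hat\Theta(\alpha)\psi(\alpha x).
\]
We only consider finite places $v$ at which $\psi_v$ has level $0$ and $K'$ contains $\GL_2(\Fo_v)$. Implied constants in this section depend only on $F$, $\psi$, $K'$ and the bounds for finitely many derivatives of $\Theta$.

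\begin{lem}\label{lem:GL2}
We have
\begin{equation}\label{eqn:dual}
\sum_{\alpha}\Phi_v(\alpha)\hat\Theta(\alpha)\ll q_v|t|^{1/2}.
\end{equation}
Moreover, if $P\ge2$ and $|t|\ge P^{-3}$, then
\begin{equation}\label{eqn:direct}
\sum_{P<q_v\le2P}\ \sum_{\alpha\ne1}|\Phi_v(\alpha)\hat\Theta(\alpha)|\ll P^{-1/2}|t|^{-1/2}.
\end{equation}
\end{lem}

\begin{proof}
Fix a norm $\|\cdot\|$ on $F\otimes\BR$. Distinct elements of a fractional ideal $\Fb$ are at distance $\gg\mathrm N(\Fb)^{1/d}$, so the number of nonzero elements of norm at most $y$ is $\ll y^d/\mathrm N(\Fb)$. Hence, for every $y>0$,
\begin{equation}\label{eqn:lattice}
\sum_{0\ne\xi\in\Fb}(1+y\|\xi\|)^{-d-1}\ll y^{-d}\,\mathrm N(\Fb)^{-1}.
\end{equation}
Write $n^-(x)$ for the transpose of $n(x)$. There is a fractional ideal $\Fa\ni1$, prime to all the places we consider, which contains every $\alpha\in F$ such that $\psi(\alpha\,\cdot)$ is trivial on the group of $x\in\BA_{\rm fin}$ with $n(x),n^-(x)\in K'$. In particular, $\hat\Theta$ is supported on $\Fa$.

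We begin with~\eqref{eqn:direct}. Put $\rho(\alpha)=1+t\|\alpha\|$. Since $n(x)a(t)=a(t)n(x/t)$, Parseval's formula for the derivatives of $\Theta$ gives
\[
\sum_\alpha\rho(\alpha)^{2d+2}|\hat\Theta(\alpha)|^2\ll1 .
\]
For $\alpha\in\Fa$ with $\alpha\ne1$, put $\mu(\alpha)=\sum_{P<q_v\le2P}|\Phi_v(\alpha)|$. This is at most the number of primes of norm greater than $P$ dividing the integral ideal $(\alpha-1)\Fa^{-1}$. That ideal has norm $\ll\rho(\alpha)^dP^3$, so $\mu(\alpha)\ll\rho(\alpha)$. We now apply~\eqref{eqn:lattice} to $\alpha-1$, with $\Fb=\Fa\Fp_v^2$ and with $\Fb=\Fa\Fp_v$, and get
\[
\sum_{\alpha\ne1}\frac{\mu(\alpha)^2}{\rho(\alpha)^{2d+2}}\ll\sum_{\alpha\ne1}\frac{\mu(\alpha)}{\rho(\alpha)^{d+1}}\ll\sum_{P<q_v\le2P}\frac1{q_v^2|t|}\ll\frac1{P|t|}.
\]
The Cauchy--Schwarz inequality gives~\eqref{eqn:direct}.

We turn to~\eqref{eqn:dual}. By~\eqref{eqn:Phi}, the sum in question is
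\[
q^{-2}\sum_{x\in X_v}\psi_v(-x)\,\Theta(n(x)a(t)),
\]
where $x$ is placed at $v$. For $x\in X_v$ we have
\[
n(x)=n^-(x^{-1})\begin{pmatrix}x&0\\0&x^{-1}\end{pmatrix}\begin{pmatrix}x^{-1}&1\\-1&0\end{pmatrix},
\]
and the last matrix lies in $\GL_2(\Fo_v)$. So $\Theta(n(x)a(t))=\Theta(n^-(x^{-1})g)$, where $g=a(t)\diag(\varpi_v^{-2},\varpi_v^2)$. Expand
\[
\Theta(n^-(y)g)=\sum_{\xi\in F}\check\Theta(\xi)\psi(\xi y).
\]
Since $n^-(y)g=g\,n^-(t\varpi_v^{-4}y)$, the function $\check\Theta$ is supported on $\Fa\Fp_v^{-4}$, and Parseval's formula gives $\sum_\xi(1+\|\xi\|/t)^{d+1}|\check\Theta(\xi)|^2\ll1$. By~\eqref{eqn:lattice} and the Cauchy--Schwarz inequality,
\[
\sum_{\xi\ne0}|\check\Theta(\xi)|\ll q^2|t|^{1/2}.
\]
The coefficient of $\check\Theta(\xi)$ in our sum is
\[
q^{-2}\sum_{u\in(\Fo/\Fp^2)^\times}\psi_v\left(\varpi^{-2}(bu^{-1}-u)\right),\qquad b=\xi\varpi^4\in\Fo .
\]
Summing first over cosets of $1+\Fp$, we see that only those with $u^2\equiv-b\pmod\Fp$ contribute. So this coefficient vanishes for $\xi=0$, and is always at most $2q^{-1}$ in absolute value. This gives~\eqref{eqn:dual}.
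\end{proof}

\section{Central values}\label{S:central}

The main term in our period will be the one with $\alpha=1$. We first show that the archimedean components can be chosen so that it is a product of local integrals.

\begin{lem}\label{lem:mainterm}
Suppose given $f_{i,v}\in\CK(\pi_{i,v})$, for all $i$ and all finite $v$, equal to the function~\eqref{eqn:shintani} for almost all $v$. There are $f_v\in\CS_v$, for $v$ infinite, and a constant $M_\infty>0$ such that the functions $f_i=\prod_{v\mid\infty}f_v\prod_{v<\infty}f_{i,v}$ satisfy $I_1(f_i,t)=0$ for $t\notin[\frac12,2]$ and
\[
\int_{\BR_+}I_1(f_i,t)\,\frac{dt}t=M_\infty\prod_{v<\infty}\CO_v(f_{i,v}).
\]
\end{lem}

\begin{proof}
Modulo $U$ on the left, the matrices with $h_{m,1}\ne0$ are parametrized by
\[
(g,y,x)\longmapsto y\begin{pmatrix}0&g\\1&x\end{pmatrix},
\]
with $g\in U_{m-1}\bs G_{m-1}$, $y$ a nonzero scalar, and $x$ a row vector. Unfolding the sum over $x$ gives
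\[
I_1(f_i,t)=\int_{[U_{m-1}]}\sum_{\gamma}\int_{\BA^{m-1}}f_i\left(t\begin{pmatrix}0&\gamma u\\1&x\end{pmatrix}\right)\psi^{-1}(x_1)\psi^{-1}(u)\,dx\,du,
\]
where $\gamma$ runs over $U_{m-1}(F)\bs G_{m-1}(F)$. We let $u$ run over a relatively compact fundamental domain $\Omega$. For $v$ infinite, we take $f_v$ supported in a small neighbourhood of $(g,y,x)=(1,1,0)$, and such that $f_v(y\,w(x))\psi_v^{-1}(x_1)$ is nonnegative, and positive at $(y,x)=(1,0)$.

Consider a point where the integrand is nonzero. Then $t\in[\frac12,2]$, and the archimedean component of $\gamma u$ is close to the base point of $U_{m-1}\bs G_{m-1}$. By the product formula, the norm of the finite part of $\det\gamma$ is bounded below. Now, on the support of $f_{i,v}$, the diagonal entries in the Iwasawa decomposition are bounded, and for almost all $v$ they are integral. So the part of the support of $\prod_{v<\infty}f_{i,v}$ on which $|\det|$ is bounded below is compact modulo $U(\BA_{\rm fin})$. It follows that $\gamma u$ lies in a fixed compact subset of $U_{m-1}(\BA)\bs G_{m-1}(\BA)$, and so $\gamma$ lies in a finite set, which does not grow as the neighbourhoods shrink.

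If $\gamma$ is not the trivial coset, then the archimedean component of $\gamma\overline\Omega$ has compact image not containing the base point. So, once the neighbourhoods are small enough, only $\gamma=1$ contributes, and
\[
I_1(f_i,t)=\int_{\BA^{m-1}}f_i(t\,w(x))\psi^{-1}(x_1)\,dx .
\]
This is a product of local integrals, and $t$ only affects the archimedean ones. Their product has positive integral $M_\infty$ over $\BR_+$.
\end{proof}

Let the $f_i$ be as in Lemma~\ref{lem:mainterm}, and put $M_i=M_\infty\prod_{v<\infty}\CO_v(f_{i,v})$. For a finite place $v$ of large norm, let $f_i^{(v)}$ be obtained from $f_i$ by multiplying its $v$-component by $\Phi_v(h_{m,1})$. Our main estimate is:

\begin{prop}\label{prop:moment}
For each $i$, and for $P$ large,
\[
\sum_{P<q_v\le2P}\left|J(f_i^{(v)})-(1-q_v^{-1})M_i\right|\ll P^{3/4}.
\]
\end{prop}

\begin{proof}
We drop the index $i$. The $(m,1)$ entry of $\gamma ut$ is $\gamma_{m,1}t$, and $t$ is trivial at $v$, so
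\[
J(f^{(v)})=\int_{\BR_+}\sum_{\alpha\in F}\Phi_v(\alpha)I_\alpha(f,t)\,\frac{dt}t .
\]
By Proposition~\ref{prop:GL2}, we have $I_\alpha(f,t)=|t|^\kappa\hat\Theta_t(\alpha)$, with $\kappa\ge0$, and Lemma~\ref{lem:GL2} applies to $\Theta_t$ with constants independent of $t\le1$ and of $v$.

In the range $|t|\le P^{-5/2}$ we use~\eqref{eqn:dual}. Its contribution is $O(P^{-1/4})$ for each $v$, so $O(P^{3/4})$ in total.

In the range $|t|\ge P^{-5/2}$, the term $\alpha=1$ contributes exactly $\Phi_v(1)M=(1-q_v^{-1})M$, by Lemma~\ref{lem:mainterm}. By~\eqref{eqn:direct}, the terms with $\alpha\ne1$ and $P^{-5/2}\le|t|\le1$ contribute $O(P^{-1/2}P^{5/4})=O(P^{3/4})$ in total. Finally, if $I_\alpha(f,t)\ne0$, then $\alpha$ lies in a fixed fractional ideal and $t\|\alpha\|$ is bounded, since the archimedean components of $f$ have compact support modulo $U$. So only finitely many $\alpha$ appear for $t\ge1$. For $P$ large, $\Phi_v$ vanishes at all of them other than $1$.
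\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $c_1\ne0$. We choose $\psi$ to have level $2$ at some finite place $v_0$. Let $S$ be the set of finite places at which $\psi_v$ has nonzero level or some $\pi_i$ is ramified. For finite $v\notin S$, write $A_{i,v}$ for the Satake parameter of $\pi_{i,v}$.

For $v\in S$, Lemmas~\ref{lem:companion} and~\ref{lem:twist} give a constant matched family $f_{i,v}=f_v$ with $\CO_v(f_v)\ne0$, and we take $f_{v_0}$ to be elliptic. We choose $\Fn$, supported on $S$, to be divisible by the conductor of every representation occurring in these families.

By strong multiplicity one~\cite{JS81}, there are distinct finite places $v_2,\dots,v_r$ outside $S$ with $A_{j,v_j}\ne A_{1,v_j}$. For $v=v_j$, we put $f_{i,v}=R(T_j)f_{A_{i,v}}$, where $T_j$ is chosen by Lemma~\ref{lem:separate} so that $\CO_v(f_{1,v})\ne0$ and $\CO_v(f_{j,v})=0$. At the other finite places we put $f_{i,v}=f_{A_{i,v}}$, so that $\CO_v(f_{i,v})=1$. We choose the archimedean components by Lemma~\ref{lem:mainterm}. Then $M_1\ne0$, while $M_j=0$ for $j\ge2$.

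By Proposition~\ref{prop:moment}, we have $\sum_ic_iJ(f_i^{(v)})\ne0$ for all but $O(P^{3/4})$ of the places with $P<q_v\le2P$. Summing over dyadic intervals, the same holds for the places with $q_v\le P$. Let $v$ be one of the remaining places, of large norm. The functions $f_i^{(v)}$ are matched at every place, by Lemma~\ref{lem:multiplier} at $v$ and by construction elsewhere, and each $\CP_{f_i^{(v)}}$ is cuspidal by Lemma~\ref{lem:cusp}. So Proposition~\ref{prop:reduction} gives $\tau\in\CT_m$ with $\sum_ic_iL(\frac12,\pi_i\times\tau)\ne0$. Its local components occur in our families, so its conductor is $\Fp_v^2$ times a divisor of $\Fn$.
\end{proof}

\begin{cor}\label{cor:main}
Over every number field, Conjecture $\CC(N,m)$ holds whenever $N/2\le m<N$.
\end{cor}

\begin{proof}
The number of prime ideals of norm at most $P$ is asymptotic to $P/\log P$, and distinct primes not dividing $\Fn$ give representations of distinct conductors. So Theorem~\ref{thm:main} produces infinitely many $\tau$. Part (i) is the case $r=1$. For part (ii), if $\pi\not\simeq\pi'$, then the case $r=2$, with $(c_1,c_2)=(1,-c)$, contradicts the hypothesis.
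\end{proof}

\end{document}
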